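\documentclass[12pt, oneside, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,microtype,hyperref}
\usepackage[letterpaper,textwidth=5.75in]{geometry}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
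\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\title[Rigidity of the Torelli morphism]{The rigidity of the Torelli morphism in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that an abelian scheme of dimension at most $g$ over the moduli stack
of pointed curves of genus $g\geq3$ in characteristic $p$ is either isogenous
to a constant one or isomorphic to a Frobenius twist of the universal
Jacobian. This is the analogue of Farb's global rigidity theorem for the
period mapping. The proof rests on showing that every stratified bundle on
this stack has regular singularities.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
The Jacobian is the oldest way of making an abelian variety out of a curve.
Farb \cite{Farb} proved that over $\CC$ it is the only one of its size: if
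$g\geq3$ and $h\leq g$, the only nonconstant holomorphic map of orbifolds
$\cM_{g,n}\to\cA_h$ is the Torelli map. Codogni, Gonz\'alez-Alonso and Torelli
\cite{CGT} proved that the Torelli map is also infinitesimally rigid.
In positive characteristic, the best result we know of is the recent theorem
of Cheng \cite[Theorem 1.17]{Cheng} that the Torelli morphism is
infinitesimally rigid there too. Cheng suggests that Farb's global questions
can be addressed in positive characteristic once they are suitably formulated,
and leaves them open \cite[\S1.5.2]{Cheng}.

There are two difficulties. The statement must change, because one can compose
with Frobenius and because abelian varieties can move within an isogeny class.
And Farb's proof begins with the mapping class group, whereas wild
ramification usually makes the fundamental group of an open variety much
larger in characteristic $p$ than over $\CC$. We show that the boundary of
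$\cM_{g,n}$ is too negative to support any irregularity, and we use this to
prove global rigidity for all $g\geq3$, all $n$ and all $p$.

\subsection{}\label{sec:notation}
Fix an algebraically closed field $k$ of characteristic $p>0$ and integers
$g\geq3$, $n\geq0$. Let $\cM:=\cM_{g,n}$ be the stack over $k$ of smooth proper
curves of genus $g$ with $n$ distinct ordered points, $\overline\cM$ its
compactification by stable curves, $\cC\to\cM$ the universal curve and $J$ its
Jacobian. The stack $\cM$ is smooth and irreducible \cite{DM}. As a general
curve of genus $g$ has no automorphisms, a dense open substack of $\cM$ is a
scheme; we call its function field $K$. We write $\Mod_{g,n}$ for the pure
mapping class group, and $\cA_h$ for the stack of principally polarized
abelian varieties of dimension $h$.

A superscript $(p^m)$ denotes pullback along the $m$-th power of the absolute
Frobenius of the base. Thus $J^{(p^m)}$ is classified by the Torelli morphism
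followed by the $m$-th power of the $k$-linear Frobenius of $\cA_g$.

Over a normal base, a homomorphism between the generic fibers of two abelian
schemes extends uniquely \cite[I, Proposition 2.7]{FC}. By \'etale descent the
same holds over $\cM$, and we use this without further comment.

\subsection{}\label{sec:isoconstant}
Let $A$ be an abelian scheme over $\cM$.
\begin{definition*}
We call $A$ \emph{constant} if $A\simeq B\times\cM$ for an abelian variety $B$
over $k$, and \emph{isoconstant} if there is such a $B$ and an isogeny
$B\times\cM\to A$.
\end{definition*}
In characteristic zero the two notions agree. In characteristic $p$ they
differ, since an abelian variety can have continuous families of infinitesimal
subgroups.

\subsection{}\label{sec:def_regular}
Let $X$ be a smooth Deligne-Mumford stack of finite type over $k$, let
$D\subset X$ be a reduced divisor, and put $U:=X\smallsetminus D$. Let $\cD_X$
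be the sheaf of all $k$-linear differential operators on the \'etale site of
$X$, and $\cD_X^{\leq m}$ the subsheaf of operators of order at most $m$.
A \emph{stratified bundle} on $U$ is a $\cD_U$-module which is locally free of
finite rank over $\cO_U$. If $f:Y\to U$ is finite \'etale, then $f_*\cO_Y$ is
an example.

Let $R$ be the local ring of an \'etale chart of $X$ at a generic point of the
preimage of $D$, and let $F:=\Frac R$. We may choose \'etale coordinates
$t,x_2,\ldots,x_d$ near that point with $t$ a uniformizer of $R$. Write
$\partial_t^{(m)}$ and $\partial_x^{(\alpha)}$ for the divided derivatives, and
put
\[\theta_m:=t^m\partial_t^{(m)}.\]
Together with $R$, the $\theta_m$ and the $\partial_x^{(\alpha)}$ generate the
ring of logarithmic differential operators. Following Gieseker \cite{Gieseker}
and Kindler \cite{Kindler}, we call a stratified bundle on $U$
\emph{regular singular along $D$} if, for every such $R$, its fiber over $F$
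contains an $R$-lattice stable under these operators. A finite \'etale cover of
$U$ is \emph{tame along $D$} if it is tamely ramified over every such $R$.

\subsection{}\label{sec:main}
Our main result is the following.
\begin{theorem*}
Let $A$ be an abelian scheme over $\cM$ of relative dimension $h\leq g$.
\begin{enumerate}[label=(\roman*)]
\item\label{main:rigid} If $A$ is not isoconstant, then $h=g$ and
$A\simeq J^{(p^m)}$ for a unique $m\geq0$. The canonical polarization is the
only principal polarization of $J^{(p^m)}$.
\item\label{main:ordinary} If $A$ is isoconstant and has a geometric fiber of
$p$-rank at least $h-1$, then $A$ is constant. Consequently, a nonconstant
morphism $\cM\to\cA_h$ with $h\leq g$ whose image meets the ordinary locus is
the Torelli morphism followed by a power of Frobenius.
\item\label{main:curves} If $A$ is not isoconstant and is the Jacobian of a
smooth proper family of curves $\cC'\to\cM$, then $\cC'\simeq\cC^{(p^m)}$.
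In particular, every dominant morphism $\cM_{g,n}\to\cM_g$ is the forgetful
morphism followed by a power of Frobenius.
\item\label{main:example} If $g=3$ and $h\in\{2,3\}$, then $A$ can be
isoconstant without being constant. For $p$ odd there are principally
polarized examples.
\end{enumerate}
\end{theorem*}
No polarization is assumed in \ref{main:rigid}. By \ref{main:example} there is
a nonconstant morphism $\cM_3\to\cA_2$ in every odd characteristic. So Farb's
statement, read literally, is false in characteristic $p$ even up to Frobenius,
and `isoconstant' cannot be replaced by `constant' in \ref{main:rigid}.
We do not classify the isoconstant families of $p$-rank less than $h-1$; in
particular, we do not decide whether nonconstant ones with $h\leq g$ exist for
$g\geq4$.

\subsection{}\label{sec:main_regular}
The geometric input is a regularity theorem.
\begin{theorem*}\leavevmode
\begin{enumerate}[label=(\roman*)]
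\item\label{reg:strat} Every stratified bundle on $\cM$ is regular singular
along the boundary of $\overline\cM$.
\item\label{reg:pi1} Every finite \'etale cover of $\cM$ is tame along the
boundary, and there is a homomorphism $\Mod_{g,n}\to\pi_1(\cM)$ with dense
image.
\end{enumerate}
\end{theorem*}
Both parts fail for $\cM_2$, whose coarse space is affine and which therefore
has infinitely many Artin-Schreier covers.

The theorem follows from a numerical criterion for regularity, proved in
\S\ref{sec:regular} and checked on the boundary in \S\ref{sec:boundary}.
Behind the criterion is a principle of Kato \cite{Kato} and Saito \cite{Saito}:
wild ramification along a divisor produces a nonzero twisted differential form
on that divisor. We use principal symbols in place of their forms. This needs
no ramification theory and applies to bundles with infinite monodromy.
Theorem~\ref{sec:main} is deduced in \S\ref{sec:abelian}, where the first step,
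an appeal to a theorem of Korkmaz, is taken from Farb's proof.

\section{Regular singularities}\label{sec:regular}
In this section we keep the notation of \S\ref{sec:def_regular}. The first two
subsections are local. They are variants of the theory of exponents of
\cite{Gieseker} and of the comparison with tameness in \cite{Kindler}, and we
give proofs in the form we need.

\subsection{}\label{sec:exponents}
One has $\theta_m(t^j)=\binom jm t^j$ for all $j\in\ZZ$. By Lucas's theorem,
the functions $a\mapsto\binom am$ form a basis of the $k$-algebra of locally
constant functions on $\ZZ_p$. Hence the $k$-span $\Theta$ of the $\theta_m$ is
an algebra, isomorphic to this algebra of functions.

Let $V$ be the fiber over $F$ of a stratified bundle. For $f\in F$ and
$v\in V$ we have the Leibniz rule
\[\theta_m(fv)=\sum_{i=0}^m\theta_i(f)\,\theta_{m-i}(v),\]
and $\theta_i(R)\subset t^iR$. Hats will denote $t$-adic completion; the
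differential operators extend to $\widehat V$ by continuity. For $a\in\ZZ_p$,
let $\widehat V_a$ be the set of $v\in\widehat V$ with
$\theta_mv=\binom amv$ for all $m$. Consider the condition
\begin{equation}\label{eq:bounded}\tag{$\ast$}
\text{some lattice $E\subset V$ and some $c$ satisfy
$\theta_mE\subset t^{-c}E$ for all $m$.}
\end{equation}
\begin{lemma*}
The set $\kappa:=\widehat F_0$ is a coefficient field of $\widehat R$.
Suppose $V$ satisfies \eqref{eq:bounded}. Then the $\widehat V_a$ are
finite-dimensional over $\kappa$, vanish outside finitely many cosets of $\ZZ$,
and span $\widehat V$ over $\widehat F$. Moreover $V$ contains a lattice stable
under all the $\theta_m$ and $\partial_x^{(\alpha)}$.
\end{lemma*}
\begin{proof}
Assume \eqref{eq:bounded}. Then $\Lambda:=\sum_mR\,\theta_m(E)$ is a lattice.
By the Leibniz rule, each $t^j\Lambda$ is stable under $\Theta$, and $\Theta$
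acts $R/t$-linearly on $\Lambda/t\Lambda$. As $\Theta$ is commutative and
spanned by idempotents, $\Lambda/t\Lambda$ is a sum of eigenspaces, indexed by
a finite set $S\subset\ZZ_p$. By Vandermonde's identity, the eigenspaces of
$t^j\Lambda/t^{j+1}\Lambda$ are indexed by $S+j$.

The maximal ideals of $\Theta$ are idempotent, so each $\Lambda/t^j\Lambda$ is
also a finite sum of eigenspaces. The transition maps on eigenspaces are
therefore surjective, and in the limit
\[\widehat V_a\cap\widehat\Lambda\longrightarrow(\Lambda/t\Lambda)_a\]
is surjective. Conversely, if an element of $\widehat V_a$ lies in
$t^j\widehat\Lambda$ but not in $t^{j+1}\widehat\Lambda$, then $a-j\in S$.

Apply this to $V=F$ and $\Lambda=R$, where $S=\{0\}$. We find that the ring
$\kappa$ lies in $\widehat R$ and maps isomorphically to $R/t$.
For general $V$, the filtration of the $\kappa$-vector space $\widehat V_a$ by
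the $t^j\widehat\Lambda$ has finitely many nonzero graded pieces, each of
finite dimension, and has none unless $a\in S+\ZZ$.

So $\Lambda':=\sum_{a\in S}\widehat R\,\widehat V_a$ is finitely generated, and
it contains $\widehat\Lambda$ by Nakayama's lemma. The operators
$\partial_x^{(\alpha)}$ commute with $\Theta$ and so preserve each
$\widehat V_a$. By the Leibniz rule, $\Lambda'$ is stable under the $\theta_m$
and the $\partial_x^{(\alpha)}$. The required lattice is $\Lambda'\cap V$.
\end{proof}

\subsection{}\label{sec:tame}
For covers, the same condition gives tameness.
\begin{lemma*}
Let $f:Y\to U$ be finite \'etale and let $V$ be the fiber of $f_*\cO_Y$ over
$F$. If $V$ satisfies \eqref{eq:bounded}, then $f$ is tamely ramified over $R$.
\end{lemma*}
\begin{proof}
The algebra $\widehat V$ is a product of finite separable extensions of
$\widehat F=\kappa((t))$. Let $L$ be one of them. An idempotent is a $p^i$-th
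power for every $i$, so it commutes with all differential operators. Hence $L$
is stable under $\Theta$ and is spanned over $\widehat F$ by its eigenspaces
$L_a$.

The Leibniz rule holds for products in $L$ and gives $L_aL_b\subset L_{a+b}$.
So $\{a\mid L_a\ne0\}$ is a submonoid of $\ZZ_p$ which contains $\ZZ$ and has
finite image in $\ZZ_p/\ZZ$. It therefore equals $\frac1e\ZZ$ for some $e$
prime to $p$. The ring $\kappa':=L_0$ is a finite field extension of $\kappa$.
It is separable, because an irreducible polynomial over $\kappa$ stays
irreducible over $\kappa((t))$ and $L/\widehat F$ is separable.

Choose $0\ne u\in L_{1/e}$, so that $u^e/t\in\kappa'^{\times}$. Any eigenvector
can be moved into $\kappa'$ by multiplying by powers of $u$ and $t$. Thus
$L=\kappa'((t))(u)$, which is tame over $\kappa((t))$.
\end{proof}

\subsection{}\label{sec:criterion}
We come to the criterion. Suppose now that $D$ is smooth and irreducible.
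\begin{proposition*}
Let $Z$ be a smooth proper connected curve over an algebraically closed
extension of $k$, and let $z:Z\to D$ be a dominant $k$-morphism. Assume that
\begin{enumerate}[label=(\alph*)]
\item $\delta:=\deg z^*\cO_X(-D)$ is positive, and
\item $z^*\Omega^1_X$ is a successive extension of line bundles of degree at
most $\delta$.
\end{enumerate}
Then every stratified bundle on $U$ is regular singular along $D$, and every
finite \'etale cover of $U$ is tame along $D$.
\end{proposition*}
\begin{proof}
By Lemmas~\ref{sec:exponents} and \ref{sec:tame}, it is enough to prove
\eqref{eq:bounded} for every stratified bundle $\mathcal V$ on $U$.
Let $j:U\hookrightarrow X$ be the inclusion, and choose a reflexive coherent
subsheaf $\mathcal E\subset j_*\mathcal V$ extending $\mathcal V$.

By the Leibniz rule, $\cD_X^{\leq m}\cdot\mathcal E$ is a coherent subsheaf of
$j_*\mathcal V$. Let $N_m\geq0$ be the least integer such that
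\[\cD_X^{\leq m}\cdot\mathcal E\subset\mathcal E(N_mD).\]
As $\mathcal E$ is reflexive, an inclusion of this kind can be tested at the
generic point of $D$. We have $0=N_0\leq N_1\leq\cdots$, and we claim that
$N_m-m$ is bounded above.

Suppose that $N_m>N_{m-1}$. Send a pair of local sections
$(P,v)$ of $\cD_X^{\leq m}\times\mathcal E$ to the class of $Pv$ modulo
$\mathcal E((N_m-1)D)$. This class vanishes if $P$ has order less than $m$.
Since $[P,f]$ has order less than $m$ for any function $f$, the pairing is
$\cO_X$-bilinear. As
$\cD_X^{\leq m}/\cD_X^{\leq m-1}=(\Sym^m\Omega_X^1)^\vee$, we obtain a map of
coherent sheaves
\[\sigma_m:(\Sym^m\Omega^1_X)^\vee\otimes\mathcal E\longrightarrow
\mathcal E(N_mD)|_D.\]
It is nonzero at the generic point of $D$ by the minimality of $N_m$.

Let $\mathcal E_Z$ be the quotient of $z^*\mathcal E$ by its torsion. Since $z$
sends the generic point of $Z$ to that of $D$, the map $\sigma_m$ induces a
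nonzero map of vector bundles
\[(\Sym^mz^*\Omega^1_X)^\vee\otimes\mathcal E_Z\longrightarrow
\mathcal E_Z\otimes z^*\cO_X(N_mD).\]
Write $\mathcal E_Z$ as a successive extension of line bundles, with degrees in
an interval $[-b,b]$. The integer $b$ does not depend on $m$. By (b), the
source is a successive extension of line bundles of degree at least
$-m\delta-b$. The target is a successive extension of line bundles of degree at
most $b-N_m\delta$. A nonzero map between the two induces a nonzero map from
one of the former line bundles to one of the latter. Hence
$-m\delta-b\leq b-N_m\delta$, and by (a),
\[N_m\leq m+2b.\]
By induction, this bound also holds for those $m$ with $N_m=N_{m-1}$, which
proves the claim. In local coordinates we get
$\theta_m\mathcal E=t^m\partial_t^{(m)}\mathcal E\subset t^{-2b}\mathcal E$
for all $m$, which is \eqref{eq:bounded}.
\end{proof}

\section{The boundary of the moduli stack}\label{sec:boundary}
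In this section we prove Theorem~\ref{sec:main_regular}. The curves to which we
apply Proposition~\ref{sec:criterion} are obtained by fixing the components of
a stable curve with one node and moving the special points on one component
without letting them collide.

\subsection{}\label{sec:configurations}
We use Keel's theorem \cite[Theorem 0.2]{Keel}: a nef line bundle $\mathcal L$
on a projective scheme over a field of positive characteristic is semi-ample if
its restriction to its exceptional locus is. Here the exceptional locus is the
reduced closure of the union of the subvarieties on which $\mathcal L$ is not
big. The semi-ampleness needed below is a case of Keel's own application of
this theorem to pointed curves.
\begin{lemma*}
Let $C$ be a smooth proper connected curve of genus $\gamma\geq2$ over an
algebraically closed field $k_1$ of characteristic $p$, and let $r\geq1$.
There are an algebraically closed extension $k'$ of $k_1$, a smooth proper
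connected curve $Z$ over $k'$, and $k'$-morphisms
$y_1,\ldots,y_r:Z\to C_{k'}$ of degrees $d_1,\ldots,d_r$ such that
\begin{enumerate}[label=(\roman*)]
\item the graphs of the $y_i$ are pairwise disjoint;
\item the induced $k_1$-morphism $Z\to C^r$ is dominant;
\item $0<d_i\leq d_1$ for all $i$.
\end{enumerate}
\end{lemma*}
\begin{proof}
For $r=1$ take $Z=C$ and the identity. Suppose the data are given for $r$.
Let $\Gamma_1,\ldots,\Gamma_r$ be the graphs in the surface
$T:=Z\times_{k'}C_{k'}$, and put
\[\mathcal L:=\mathrm{pr}_2^*\omega_C\otimes\cO_T(\Gamma_1+\cdots+\Gamma_r).\]
The normal bundle of $\Gamma_i$ is $y_i^*\omega_C^{-1}$ and the graphs are
disjoint, so $\mathcal L|_{\Gamma_i}$ is trivial. On any other irreducible
curve both factors of $\mathcal L$ have nonnegative degree. One of the two
degrees is positive: either the curve dominates $C_{k'}$, or it is a fiber
$Z\times\{c\}$ and meets $\Gamma_1$. So $\mathcal L$ is nef, and
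\[\mathcal L^2=\mathcal L\cdot\mathrm{pr}_2^*\omega_C=(2\gamma-2)\sum_id_i>0.\]
Its exceptional locus is thus $\coprod_i\Gamma_i$. By Keel's theorem, a power
of $\mathcal L$ defines a morphism $\varphi$ from $T$ to a projective space.
This morphism has two-dimensional image and contracts each $\Gamma_i$.

Let $H$ be the preimage under $\varphi$ of the geometric generic hyperplane; it
is a curve over an algebraically closed extension of $k'$. It misses the
$\Gamma_i$ and is irreducible by Bertini's theorem
\cite[Th\'eor\`eme 6.3]{Jouanolou}. It dominates $T$, since the universal
hyperplane section is a projective bundle over $T$. Let $Z'$ be the
normalization of $H_{\mathrm{red}}$. Put $y_i':=y_i\circ\mathrm{pr}_1$ for
$i\leq r$ and $y'_{r+1}:=\mathrm{pr}_2$. These maps satisfy (i), and they
satisfy (ii) because $T\to C^{r+1}$ is dominant.

The numerical class of $H_{\mathrm{red}}$ is $q\mathcal L$ for some rational
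$q>0$. Intersecting with the fibers of the two projections gives
\[d_i'=q(2\gamma-2+r)\,d_i\quad(i\leq r),\qquad d'_{r+1}=q\sum_id_i\leq qrd_1.\]
This proves (iii).
\end{proof}

\subsection{}\label{sec:proof_regular}
The boundary of $\overline\cM$ is a divisor with normal crossings \cite{DM},
\cite{Knudsen}. Fix one of its irreducible components, let $D$ be the dense
open part of it where the curve has exactly one node, and let $X$ be the open
substack $\cM\cup D$ of $\overline\cM$. Then $D$ is a smooth irreducible
divisor in $X$. Gluing two marked points gives an \'etale surjection
$\xi:\mathcal N\to D$, where
\[\mathcal N=\cM_{\gamma,r}\quad\text{with }\gamma=g-1,\qquad\text{or}\qquad
\mathcal N=\cM_{\gamma,r}\times\cM_{g-\gamma,r'}\quad\text{with }
\gamma\geq g/2.\]
In both cases $\gamma\geq2$, as $g\geq3$. Number the points on the curve of
genus $\gamma$ so that the first is glued, and let $\psi_1,\ldots,\psi_r$ be
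the cotangent line bundles at these points. Let $\psi'$ be the cotangent line
bundle at the other glued point. Then $\xi^*\cO_X(-D)=\psi_1\otimes\psi'$
\cite{Knudsen}, so there is an exact sequence
\[0\to\psi_1\otimes\psi'\to\xi^*\Omega^1_X\to\Omega^1_{\mathcal N}\to0.\]

Forgetting the $r$ points defines a smooth morphism
$\pi:\mathcal N\to\mathcal B$, where $\mathcal B$ is $\cM_\gamma$ or
$\cM_\gamma\times\cM_{g-\gamma,r'}$. Its fibers are configuration spaces of $r$
points on a curve, and we have an exact sequence
\[0\to\pi^*\Omega^1_{\mathcal B}\to\Omega^1_{\mathcal N}\to
\psi_1\oplus\cdots\oplus\psi_r\to0.\]
Let $C$ be the curve of genus $\gamma$ at a geometric generic point of
$\mathcal B$. Lemma~\ref{sec:configurations} gives a complete curve $Z$ mapping
dominantly to the fiber of $\pi$ at that point, hence dominantly to
$\mathcal N$ and to $D$.

On $Z$, the bundle $\pi^*\Omega^1_{\mathcal B}$ is trivial and $\psi_i$ has
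degree $(2\gamma-2)d_i$. The bundle $\psi'$ is either one of the $\psi_i$ or
trivial. Therefore
\[\delta=\deg(\psi_1\otimes\psi')|_Z\geq(2\gamma-2)d_1\geq\deg\psi_i|_Z>0
\qquad\text{for all }i.\]
The two exact sequences now show that the hypotheses of
Proposition~\ref{sec:criterion} hold. This proves
Theorem~\ref{sec:main_regular}\ref{reg:strat} and the first assertion of
\ref{reg:pi1}.

\subsection{}\label{sec:specialization}
The second assertion of \ref{reg:pi1} is now Grothendieck's specialization
theorem for the tame fundamental group \cite[Exp.~XIII]{SGA1}. We recall the
argument, since we need it for a stack.

Let $W$ be the ring of Witt vectors of $k$ and $Q$ an algebraic closure of
$\Frac W$. The stack of stable curves is smooth and proper over $W$, and its
boundary is a relative divisor with normal crossings. For $N$ prime to $p$, let
$\mathcal X_N$ be the $N$-th root stack of the associated logarithmic structure
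\cite{BV}. Over an \'etale chart on which the boundary is $t_1\cdots t_s=0$, it
is
\[\big[\Spec\cO[u_1,\ldots,u_s]/(u_i^N-t_i)\,\big/\,\mu_N^s\big].\]
This is a smooth proper Deligne-Mumford stack over $W$, and it contains
$\cM_{g,n,W}$ as a fiberwise dense open substack.

Let $Y\to\cM$ be finite \'etale. It is tame by \S\ref{sec:proof_regular}.
By Abhyankar's lemma and purity, it extends uniquely to a finite \'etale cover
of the special fiber of $\mathcal X_N$ for all sufficiently divisible $N$ prime
to $p$. By the existence theorem for proper stacks \cite[Theorem 1.4]{Olsson},
this cover lifts uniquely to a finite \'etale cover
$\mathcal Y\to\mathcal X_N$. Restricting $\mathcal Y$ to $\cM_{g,n,Q}$ defines
an exact functor between Galois categories, independent of $N$.

If $Y$ is connected, then so is $\mathcal Y_Q$, because $\mathcal Y$ is smooth
and proper over $W$ \cite[Theorem 4.17]{DM}. As $\mathcal Y_Q$ is smooth, its
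dense open substacks are connected too. So our functor corresponds to a
surjection $\pi_1(\cM_{g,n,Q})\to\pi_1(\cM)$. The source is the profinite
completion of $\Mod_{g,n}$, by the Riemann existence theorem and the invariance
of $\pi_1$ under extension of algebraically closed fields of characteristic
zero. This completes the proof of Theorem~\ref{sec:main_regular}.

\section{Abelian schemes}\label{sec:abelian}
In this section we prove Theorem~\ref{sec:main}. We first determine $A$ up to
isogeny, and then determine all the isogenies out of the generic Jacobian.

\subsection{}\label{sec:cited}
We use the following known results.
\begin{enumerate}[label=(\Alph*)]
\item\label{cite:korkmaz} (Korkmaz \cite{Korkmaz}, extending work of Franks and
Handel.) For $g\geq3$, a complex representation of $\Mod_{g,n}$ of dimension at
most $2g$ is either trivial or isomorphic to the symplectic representation on
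the first homology of the closed surface.
\item\label{cite:monodromy} (Deligne-Mumford \cite[\S5]{DM}, Ekedahl
\cite{Ekedahl}; see also \cite{AP}.) The abelian variety $J_K$ is ordinary.
The absolute Galois group of $K$ acts on $J[\ell](\overline K)$ through all of
$\Sp_{2g}(\FF_\ell)$ for every prime $\ell\ne p$, and on $J[p](\overline K)$
through all of $\GL_g(\FF_p)$.\footnote{These results are stated for $n=0$.
They hold for all $n$ because $K$ is a regular extension of the function field
of $\cM_g$.}
\item\label{cite:tate} (Zarhin, Mori; see \cite[Ch.~XII]{MB_pinceaux}.)
For abelian varieties $A_1,A_2$ over a finitely generated field $K_0$ of
characteristic $p$ and a prime $\ell\ne p$, the space
$\Hom(A_1,A_2)\otimes\QQ_\ell$ is that of Galois-equivariant maps
$V_\ell A_1\to V_\ell A_2$ of rational Tate modules.
\item\label{cite:LN} (Lang-N\'eron; see \cite{Conrad}.) For an abelian variety
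$A_K$ over $K$, there are an abelian variety $B$ over $k$ and a homomorphism
$\tau:B_K\to A_K$ with finite kernel such that $A_K(K)/\tau B(k)$ is finitely
generated.
\end{enumerate}

\subsection{}\label{sec:isogeny_class}
Fix a prime $\ell\ne p$.
\begin{proposition*}
One has $\End(J_K)=\ZZ$. An abelian scheme $A$ over $\cM$ of relative dimension
at most $g$ is either isoconstant or isogenous to $J$.
\end{proposition*}
\begin{proof}
By Theorem~\ref{sec:main_regular}\ref{reg:pi1}, restriction to $\Mod_{g,n}$ is
fully faithful on continuous $\QQ_\ell$-representations of $\pi_1(\cM)$.
Choose an embedding $\QQ_\ell\subset\CC$ and apply \ref{cite:korkmaz}.
The representation $V_\ell J$ is nontrivial by \ref{cite:monodromy}, so it
becomes the symplectic representation. It is therefore absolutely irreducible,
and $\End(J_K)=\ZZ$. Moreover $V_\ell A$ is either trivial or isomorphic to
$V_\ell J$. The same statements hold for the absolute Galois group of $K$,
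which surjects onto $\pi_1(\cM)$.

Suppose $V_\ell A$ is trivial. Then all the $\ell$-power torsion points of
$A_K$ are rational over $K$. They form a divisible group, so by \ref{cite:LN}
they lie in the image of $\tau$. As they are Zariski dense, $\tau$ is an
isogeny and $A$ is isoconstant.

Suppose instead that $V_\ell A\simeq V_\ell J$. Choose a finitely generated
subfield $k_0\subset k$ such that $A_K$ descends to the function field $K_0$ of
$\cM_{g,n,k_0}$. The image of the absolute Galois group of $K$ in that of $K_0$
is the normal subgroup $G:=\Gal(K_0^{\mathrm{sep}}/K_0k_0^{\mathrm{sep}})$.
So $\Gal(K_0^{\mathrm{sep}}/K_0)$ acts on the line
$\Hom_G(V_\ell J,V_\ell A)$ by a character $\chi$ which is trivial on $G$, and
$V_\ell A\simeq V_\ell J\otimes\chi$. Both Tate modules have determinant
$\QQ_\ell(g)$, so $\chi^{2g}=1$. After replacing $k_0$ by a finite extension
inside $k$, we may assume $\chi=1$. By \ref{cite:tate} there is then a nonzero
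homomorphism $J_K\to A_K$. It is an isomorphism on $V_\ell$, hence an isogeny.
\end{proof}

\subsection{}\label{sec:isogenies}
We write $\Fr$ and $\Ver$ for the relative Frobenius and the Verschiebung.
\begin{lemma*}
Every abelian variety over $K$ which is isogenous to $J_K$ is isomorphic to
$J_K^{(p^m)}$ for a unique $m\geq0$.
\end{lemma*}
\begin{proof}
We first show that $J_K$ is not of the form $B^{(p)}$ for an abelian variety
$B$ over $K$. If it were, it would descend to $K^p$, and the Gauss-Manin
connection would preserve the Hodge filtration on
$H^1_{\mathrm{dR}}(J_K)=H^1_{\mathrm{dR}}(\cC_K)$. For a derivation of $K$, the
induced map $H^0(\cC_K,\omega)\to H^1(\cC_K,\cO)$ is cup product with the
Kodaira-Spencer class \cite[Proposition 1.4.1.7]{Katz}. Every element of
$H^1(\cC_K,\omega^{-1})$ is such a class, as $\cM\to\cM_g$ is smooth. By Serre
duality, the product of any two sections of $\omega$ would then vanish in
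$H^0(\cC_K,\omega^2)$, which is absurd.

Now let $u:J_K\to A_K$ be an isogeny. We may assume it is not divisible by any
prime. For a prime $\ell\ne p$, the Galois module $J[\ell](\overline K)$ is
irreducible by \ref{cite:monodromy} and is not killed by $u$, so it meets
$\ker u$ trivially. Thus $\ker u$ has $p$-power order. Write
$u=v\circ\Fr^m$ with $m$ maximal, where
\[v:J':=J_K^{(p^m)}\longrightarrow A_K.\]
We will show that $v$ is an isomorphism.

Frobenius identifies the geometric $p$-torsion points of all the Frobenius
twists of $J_K$, and these form an irreducible Galois module by
\ref{cite:monodromy}. As $J'$ is ordinary and principally polarized, both the
\'etale quotient of $J'[p]$ and the Cartier dual of $J'[\Fr]$ are the \'etale
group scheme attached to this module. In particular $J'[\Fr]$ has no nonzero
proper subgroup over $K$. It is not contained in $\ker v$, by the maximality of
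$m$, so it meets $\ker v$ trivially. Hence $\ker v$ is \'etale.

Suppose $\ker v\ne0$, and let $H$ be its $p$-torsion subgroup. By
irreducibility, $H(\overline K)=J'[p](\overline K)$.

If $m\geq1$, the kernel of $\Ver:J'\to J_K^{(p^{m-1})}$ is an \'etale subgroup
with the same geometric points, so it equals $H$. Then $u$ factors through
$\Ver\circ\Fr^m=p\,\Fr^{m-1}$, contrary to our choice of $u$.

If $m=0$, put $B:=J_K/H$. Multiplication by $p$ on $J_K$ factors through an
isogeny $B\to J_K$ with kernel $J_K[p]/H\simeq J_K[\Fr]$. This kernel is killed
by Frobenius and has order $p^g$, so it is $B[\Fr]$. Then
$J_K\simeq B^{(p)}$, contrary to the first paragraph. So $v$ is an isomorphism.

Finally, an isomorphism $J_K^{(p^b)}\simeq J_K^{(p^a)}$ with $a<b$, composed
with $\Fr^{b-a}$, would give an endomorphism of $J_K^{(p^a)}$ with nonzero
infinitesimal kernel. This is impossible for an ordinary abelian variety whose
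endomorphism ring is $\ZZ$.
\end{proof}

\subsection{}\label{sec:proof_main}
We can now prove the first three parts of the main theorem.
\begin{proof}[Proof of Theorem~\ref{sec:main}\ref{main:rigid}--\ref{main:curves}]
\ref{main:rigid} The first sentence follows from
Proposition~\ref{sec:isogeny_class} and Lemma~\ref{sec:isogenies}.
As $J^{(p^m)}$ has endomorphism ring $\ZZ$, there are exactly two isomorphisms
from it to its dual, namely the canonical polarization and its negative. Only
the first is a polarization.

\ref{main:ordinary} Let $B\times\cM\to A$ be an isogeny and let $H\subset B_K$
be its generic kernel. The $p$-rank is an isogeny invariant, so $B$ has
$p$-rank at least $h-1$. Hence the local-local part of $B[p^\infty]$ is zero or
a formal group of dimension one. Over $\overline K$, the group $H$ is the
product of an \'etale group, a connected multiplicative group and a local-local
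group. Each factor comes from a subgroup of $B$ over $k$. For the first two
this is because subgroups of constant and of diagonalizable groups do not
depend on the base field. For the third it is because a formal group of
dimension one has only one subgroup of each order. So $H=(H_0)_K$ for some
$H_0\subset B$, and $A\simeq(B/H_0)\times\cM$.

A polarization of a constant abelian scheme over a connected base is constant.
The assertion about morphisms to $\cA_h$ therefore follows from
\ref{main:rigid}.

\ref{main:curves} By \ref{main:rigid}, the polarized Jacobians of $\cC'$ and
$\cC^{(p^m)}$ are isomorphic. The generic fiber of $\cC^{(p^m)}$ is not
hyperelliptic. By Torelli's theorem over $\overline K$, exactly one of the
given isomorphism and its negative comes from an isomorphism of curves, and
that isomorphism of curves is unique. The scheme of isomorphisms between the
two families is finite and unramified over $\cM$ \cite[Theorem 1.11]{DM}.
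So the isomorphism of curves is defined over a separable closure of $K$, and it
descends to $K$ by uniqueness. It extends over $\cM$ because $\cM$ is normal.

For the last sentence, the map of absolute Galois groups induced by a dominant
morphism $\cM\to\cM_g$ has open image. By \ref{cite:monodromy}, the pullback of
the universal Jacobian then has nontrivial $\ell$-adic monodromy for large
$\ell$, so it is not isoconstant.
\end{proof}

\subsection{}\label{sec:genus_three}
It remains to construct the examples in genus 3. The following fact is
classical over $\CC$; we check it in all characteristics.
\begin{lemma*}
There is a nonconstant morphism $\cM_3\to\PP^1$ over $k$.
\end{lemma*}
\begin{proof}
Let $C\to S$ be a smooth proper curve of genus 3. Its canonical system defines
a finite morphism $\varphi$ from $C$ to a $\PP^2$-bundle over $S$. The divisor
attached to the sheaf $\varphi_*\cO_C$ in \cite[Ch.~5, \S3]{GIT} is a relative
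effective Cartier divisor, and its formation commutes with base change. On a
geometric fiber it is the cycle $\varphi_*[C]$. This is a smooth quartic if the
fiber is not hyperelliptic, and twice a smooth conic if it is.

Let $q$ be the equation of a smooth conic. Its discriminant is nonzero, so the
closure of its $\SL_3$-orbit does not contain $0$. The squaring map from
quadratic to quartic forms is finite and equivariant, so the same is true of
$q^2$. As $\SL_3$ is geometrically reductive, some homogeneous invariant $I'$
of ternary quartics, of positive degree, is nonzero at $q^2$. All smooth conics
are projectively equivalent, so $I'$ is nonzero on every doubled smooth conic.
Let $I$ be the discriminant of quartics, which is nonzero exactly on the smooth
ones. Replace $I$ and $I'$ by powers so that they have the same degree.

Then $[I:I']$, evaluated on a local equation of our divisor, is everywhere
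defined and does not depend on the equation or the coordinates. It defines a
morphism $\cM_3\to\PP^1$ which takes the value $[0:1]$ exactly on the
hyperelliptic locus.
\end{proof}

Let $E$ be a supersingular elliptic curve over $k$. The subgroups of
$E\times E$ isomorphic to $\alpha_p$ are parametrized by $\PP^1$. The quotient
of $E\times E\times\PP^1$ by the universal such subgroup is an abelian surface
over $\PP^1$ whose fibers fall into infinitely many isomorphism classes
\cite{Oort}. For $p$ odd it carries a principal polarization
\cite{MB_familles}. Its pullback along $\cM_{3,n}\to\cM_3\to\PP^1$ is
isoconstant but not constant. Taking the product with a constant elliptic curve
gives an example of dimension 3. This proves
Theorem~\ref{sec:main}\ref{main:example} and completes the proof of the
theorem.

\end{document}
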